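\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Local algebras of invertible phases: \\ Chirality quantizes the type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
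\newtheorem{warning}[theorem]{Warning}

\begin{document}
\maketitle

\begin{abstract}
We determine the types of the local von Neumann factors at the boundary of a two-dimensional bosonic invertible phase with chiral central charge $c\neq0$.
They are exactly $\III_1$ and $\III_\lambda$ with $\lambda=\exp(-\pi\sqrt{|c|/(6n)})$ for a positive integer $n$.
Type II occurs if and only if $c=0$.
Our method is to split the modular flow of an interval into one flow for each end.
The central charge is then the rate at which one of these flows scales a weight, and we check that this recovers the usual central charge of a holomorphic conformal net.
The same restriction on types holds for every cone algebra of every invertible state in the plane with $c\neq0$.
No symmetry or translation invariance is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

The observables in an infinite region of a quantum lattice system generate a von Neumann factor, whose type records how the region is entangled with its complement.
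For cones in the plane, the type has been computed in several exactly solvable models.
The cone algebras of the toric code are not of type I~\cite{naaijkens}.
Those of abelian quantum double models are of type $\II_\infty$~\cite{ogata}, while Levin--Wen models can give type III~\cite{jnpw}.
The finer division into types $\III_\lambda$ also has an operational meaning, since $\lambda$ determines how well entanglement can be embezzled~\cite{lsww}.

A second line of work concerns invertible phases, which in two dimensions are expected to be classified by the chiral central charge $c$~\cite{kitaev}.
Physical arguments relate $c$ to commutators of modular Hamiltonians~\cite{kska,fan,zou}, and indicate that $c\neq0$ obstructs a tensor factorization of the Hilbert space of the edge~\cite{how}.
Sopenko constructed rigorous indices that conjecturally capture $c$~\cite{sopenko1,sopenko2}.
Jones, Sopenko and Thorngren~\cite{jst} identified invertible phases with Brauer classes of invertible quasi-local algebras on the boundary, and showed that holomorphic conformal nets give examples.

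The type is not constant on a phase.
Van Luijk, Stottmeister and Wilming~\cite{lsw} showed that every gapped phase in two or more dimensions contains models of type $\III_1$, and conjectured that some phases contain no others.
This raises the question of which types a given phase allows.
Type I can be excluded using superselection sectors~\cite{no}.
We are not aware of an earlier result that excludes type II or any $\III_\lambda$ throughout a chiral phase.

We answer this question for the boundary algebras of chiral invertible phases.
We describe such an algebra as an \emph{invertible chain} $B$ of commuting factors (Definition \ref{def:chain}).
A \emph{segment} is the algebra of a long interval, modified in an arbitrary way at each of its two ends (Definition \ref{def:segment}).
We attach to $B$ a real number $c(B)$, which is additive and depends only on the equivalence class of $B$.

\begin{theorem}[Theorem \ref{th:main}]
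Let $B$ be an invertible chain on $\Z$ and let $c=c(B)$. Consider the segments of all chains equivalent to $B$.
\begin{enumerate}
\item If $c\neq0$, the types that occur are exactly $\III_1$ and $\III_{\lambda_n}$, where
\[
\lambda_n=\exp\Big(-\pi\sqrt{\frac{|c|}{6n}}\,\Big),\qquad n=1,2,3,\dots
\]
\item If $c=0$, then $\II_\infty$ and all $\III_\lambda$ with $0\le\lambda\le1$ occur.
\end{enumerate}
\end{theorem}

Put differently, a type $\III_\lambda$ with modular period $\tau=2\pi/|\log\lambda|$ occurs precisely when $c\tau^2\in24\Z$.
For a holomorphic conformal net, $|c(B)|$ is the usual central charge (Proposition \ref{prop:cft}).
In particular a non-zero central charge makes the Brauer class non-trivial, a statement announced in~\cite{jst}.

The restriction on types also applies in the bulk.

\begin{theorem}[Theorem \ref{th:cones}]
Let $\omega$ be an invertible bosonic state in the plane, in the sense of \cite{sopenko2} or of \cite{jst}.
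There is a real number $c(\omega)$, which is additive and constant on phases.
If $c(\omega)\neq0$, every cone algebra of $\omega$ has type $\III_1$ or $\III_{\lambda_n}$ for some $n$.
\end{theorem}

Thus a chiral invertible phase contains no state with a cone algebra of type I, II or $\III_0$, nor of type $\III_\lambda$ with $\lambda<\lambda_1$.
We realize the allowed types for segments of chains only, and not for cones of lattice states.
We also do not prove the conjecture of~\cite{lsw}, which asks for type $\III_1$ alone.
Section \ref{sec:outlook} discusses what remains open.

Section \ref{sec:physics} explains heuristically why a quantization condition should appear.
In Section \ref{sec:charge} we split the modular flow of a segment and define $c$.
Section \ref{sec:types} determines the types.
We compare with conformal nets in Section \ref{sec:cft} and treat states in the plane in Section \ref{sec:plane}.
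The appendix states the standard results on von Neumann algebras that we use.

\subsubsection*{Conventions}

Hilbert spaces are separable, and tensor products of von Neumann algebras are spatial.
Weights are normal, semifinite and faithful, and $\sigma^\psi$ is the modular flow of $\psi$.
A flow is a continuous action of $\R$.
All systems are bosonic.

\section{Physical motivation}
\label{sec:physics}

This section is heuristic and is not used in the proofs.

Imagine that a region has a density matrix $e^{-K}$.
The type describes the part of the spectrum of $K$ that remains after any finite number of degrees of freedom is removed.
This part is flat for type II, and it is a lattice of spacing $|\log\lambda|$ for type $\III_\lambda$ with $0<\lambda<1$.
It fills the real line for type $\III_1$, and has arbitrarily large gaps for type $\III_0$.

In a chiral phase, the modular Hamiltonians of overlapping regions have a commutator whose expectation value is proportional to $c$~\cite{kska}.
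They should therefore behave like position and momentum, with $c$ in the role of Planck's constant.
Position and momentum cannot both be sharp.
They can both be confined to a lattice, but only if the square of the spacing divides Planck's constant.
This suggests that $c/(\log\lambda)^2$ is quantized.

To make this precise we use the fact that an interval, or a cone, has two ends.
Up to an inner term, $K$ should be a sum $K^-+K^+$ of boost generators at these ends.
If the algebra were a tensor product of a left half and a right half, the boost generated by $K^-$ would preserve $e^{-K}$.
We will see that in general it multiplies $e^{-K}$ by a scalar, and that this scalar measures $c$.

\section{Invertible chains and their central charge}
\label{sec:charge}

\subsection{Chains and segments}

\begin{definition}
\label{def:chain}
Let $X\subseteq\Z$ be an interval.
A \emph{chain} on $X$ is a family $B=(B_x)_{x\in X}$ of mutually commuting von Neumann algebras on a Hilbert space, such that $B[p,q]:=B_p\vee\dots\vee B_q$ is an infinite factor for all $p\le q$ in $X$.
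\begin{enumerate}
\item A chain is \emph{trivial} if every $B_x$ has type I.
\item Chains $B$ and $A$ on the same Hilbert space are \emph{$r$-close} if $B_x\subseteq A[x-r,x+r]$ and $A_x\subseteq B[x-r,x+r]$ whenever $[x-r,x+r]\subseteq X$.
\item A chain $B$ is \emph{invertible with spread $r\ge1$} if there is a chain $\wt B$ such that the \emph{stacking} $B\otimes\wt B=(B_x\otimes\wt B_x)_x$ is $r$-close to a trivial chain. We require $X$ to have at least $100r$ points.
\end{enumerate}
\emph{Equivalence} of chains on $\Z$ is generated by closeness, stacking with trivial chains, and compatible isomorphisms of the algebras $B[p,q]$.
\end{definition}

These are the notions of \cite{jst}, restricted to quasi-local algebras that are generated by commuting factors.
Finite intervals $X$ are only needed in Section \ref{sec:plane}.
In the rest of this section, $B$ is invertible with spread $r$ and inverse $\wt B$, and $A$ is the trivial chain close to $B\otimes\wt B$.

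\begin{definition}
\label{def:segment}
A \emph{segment} of $B$ centred at $m$ is a factor $M=L\vee R$, where $L$ and $R$ are von Neumann algebras with
\[
B[m-10r,m]\subseteq L\subseteq B[a,m],\qquad B[m,m+10r]\subseteq R\subseteq B[m,b]
\]
for some $a,b$ with $[a-10r,b+10r]\subseteq X$.
An \emph{interior} of $M$ is an algebra $I=B[p,q]$ with $[m-5r,m+5r]\subseteq[p,q]$ and $B[p-2r,q+2r]\subseteq M$.
\end{definition}

Long intervals $B[a,b]$ are segments, and $B[m-5r,m+5r]$ is always an interior.

\begin{warning}
It matters that the two ends are modified separately.
By Lemma \ref{lem:ends} below, there is always a type I factor between $I$ and $M$, but it need not be generated by a left and a right part.
\end{warning}

\subsection{Factors with two ends}

\begin{definition}
A \emph{pair of ends} of a factor $M$ is given by commuting subfactors $P^-,I,P^+$ that generate $M$ and satisfy $I'\cap M=P^-\vee P^+=P^-\otimes P^+$.
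Let $G^\pm\subseteq\Aut M$ be the group of automorphisms that fix $I\vee P^\mp$ pointwise.
A \emph{boost pair} consists of flows $\alpha$ in $G^-$ and $\beta$ in $G^+$ such that $\alpha_t\beta_t=\sigma^\psi_t$ for some weight $\psi$.
\end{definition}

The group $G^\pm$ preserves $P^\pm=(I\vee P^\mp)'\cap M$ and acts faithfully on it.
Hence $G^-$ and $G^+$ commute.
For a boost pair, $\psi\circ\alpha_s$ therefore has the same modular flow as $\psi$, and so is a multiple of $\psi$.
The multiple is measurable and multiplicative in $s$, which gives a real number $\kappa$ with
\begin{equation}
\label{eq:kappa}
\psi\circ\alpha_s=e^{\kappa s}\psi,\qquad\psi\circ\beta_s=e^{-\kappa s}\psi.
\end{equation}

\begin{lemma}
\label{lem:unique}
All boost pairs for a given pair of ends have the same $\kappa$.
\end{lemma}
\begin{proof}
Let $(\alpha',\beta')$ be a second boost pair, with weight $\psi'$.
Then $\alpha'_t\beta'_t$ and $\alpha_t\beta_t$ differ by an inner automorphism that fixes $I$, so it is implemented in $P^-\otimes P^+$.
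By Facts \ref{f:tensor} and \ref{f:lift}, there are cocycles $w_t\in P^-$ and $w'_t\in P^+$ with $\alpha'_t=\Ad w_t\circ\alpha_t$ and $\beta'_t=\Ad w'_t\circ\beta_t$.
After rescaling $\psi'$ we have $(D\psi':D\psi)_t=w_tw'_t$.

On the factor $M\otimes M_2(\C)$, consider the commuting flows
\[
\Ad\operatorname{diag}(1,w_t)\circ(\alpha_t\otimes\id),\qquad\Ad\operatorname{diag}(1,w'_t)\circ(\beta_t\otimes\id).
\]
Their product is the modular flow of $\psi\oplus\psi'$.
The first flow thus scales $\psi\oplus\psi'$ at a single rate.
It restricts to $\alpha$ and $\alpha'$ on the two diagonal corners.
\end{proof}

\begin{example}
\label{ex:product}
If $M=N^-\otimes N^+$ and the boost pair is $(\sigma^{\chi^-}\otimes\id,\ \id\otimes\sigma^{\chi^+})$, then both flows preserve $\chi^-\otimes\chi^+$. So $\kappa=0$.
\end{example}

\subsection{Splitting the modular flow}

Let $M$ be a segment centred at $m$ with interior $I=B[p,q]$, and put $P=I'\cap M$.
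Let $P^-$ consist of the elements of $P$ that lie in some $B[a',m]$, and $P^+$ of those that lie in some $B[m,b']$.
Choose a segment $\wt M$ of $\wt B$ centred at $m$ for which $\wt I=\wt B[p,q]$ is an interior, for instance $\wt B[a,b]$.
We use the same $a,b$ for both segments, and define $\wt P$ and $\wt P^\pm$ in the same way.

\begin{lemma}
\label{lem:ends}
\begin{enumerate}
\item There are factorizations $M\otimes\wt M=N^-\otimes N^+$ and $I\otimes\wt I=J^-\otimes J^+$, and type I factors $F^\pm$ with $J^\pm\subseteq F^\pm\subseteq N^\pm$.
The algebras $Q^\pm=(J^\pm)'\cap N^\pm$ satisfy $Q^\pm=P^\pm\otimes\wt P^\pm$ and $N^\pm=J^\pm\vee Q^\pm$.
\item The algebras $P^-,I,P^+$ give a pair of ends of $M$. The factors $P^\pm$ are infinite, with $P^-\subseteq B[a-2r,p+2r]$ and $P^+\subseteq B[q-2r,b+2r]$.
\item There is a type I factor $F$ with $I\subseteq F\subseteq M$.
\end{enumerate}
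\end{lemma}
\begin{proof}
Both $M\otimes\wt M$ and $I\otimes\wt I$ contain the type I factor $A[m-r,m+r]$.
Each is generated by a subset of $A[a-r,m+r]$ and a subset of $A[m-r,b+r]$.
By Fact \ref{f:tensor} they factorize along $A[a-r,m]\otimes A[m+1,b+r]$.
This defines the factors $N^\pm$ and $J^\pm$, and we can take $F^-=A[p-r,m]$ and $F^+=A[m+1,q+r]$.
Since $Q^\pm=((J^\pm)'\cap F^\pm)\otimes((F^\pm)'\cap N^\pm)$, it is a factor and $J^\pm\vee Q^\pm=N^\pm$.
Taking relative commutants gives
\[
P\otimes\wt P=Q^-\otimes Q^+.
\]
Therefore $(I\vee P)\otimes(\wt I\vee\wt P)=M\otimes\wt M$, and so $M=I\vee P$.

Write $B^-=B[a-2r,p+2r]$ and $B^+=B[q-2r,b+2r]$, and similarly for $\wt B$.
As $I\otimes\wt I$ contains $A[p+r,q-r]$, we have $Q^\pm\subseteq B^\pm\otimes\wt B^\pm$.
The two algebras $B^\pm\otimes\wt B^\pm$ lie in the commuting type I factors $A[a-3r,p+3r]$ and $A[q-3r,b+3r]$, so they generate their tensor product.
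In particular $P\subseteq B^-\otimes B^+$.

Let $x\in P$ and let $f$ be a normal functional on $B^+$.
Then $(\id\otimes f)(x)\otimes1$ is a slice of $x\otimes1\in Q^-\otimes Q^+$, so it lies in $Q^-\subseteq P\otimes\wt P$.
Thus $(\id\otimes f)(x)\in P\cap B^-$.
The same holds on the other side, and we get $P=(P\cap B^-)\otimes(P\cap B^+)$.
Doing this for $\wt P$ as well gives $Q^\pm=(P\cap B^\pm)\otimes(\wt P\cap\wt B^\pm)$, so the algebras $P\cap B^\pm$ are factors.
Now $P^-$ contains $P\cap B^-$ and commutes with $P\cap B^+$, so it equals $P\cap B^-$. The same applies to $P^+$.
These factors contain $B_{p-1}$ and $B_{q+1}$ respectively, so they are infinite.

For the last claim we argue as in \cite{dl}.
The algebra $I\otimes1$ lies in the type I factor $F^-\otimes F^+$, which commutes with $M'\otimes1$.
Hence $I\vee M'\cong I\otimes M'$.
The commutants $P$ and $I'\otimes M$ are infinite, so this isomorphism is implemented by a unitary $\mathcal H\to\mathcal H\otimes\mathcal H$, where $\mathcal H$ is the Hilbert space of $B$.
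Let $F$ be the preimage of the bounded operators on the first copy of $\mathcal H$.
\end{proof}

The modular flow of $M\otimes\wt M=N^-\otimes N^+$ is a product up to inner automorphisms.
The next lemma passes this property to $M$.

\begin{lemma}
\label{lem:descent}
Let $P^\pm$ and $\wt P^\pm$ be infinite factors, and let $\gamma\in\Aut(P^-\otimes P^+)$ and $\wt\gamma\in\Aut(\wt P^-\otimes\wt P^+)$.
Suppose that, up to an inner automorphism, $\gamma\otimes\wt\gamma$ is a product automorphism of $(P^-\otimes\wt P^-)\otimes(P^+\otimes\wt P^+)$.
Then $\gamma$ is a product automorphism up to an inner automorphism.
\end{lemma}
\begin{proof}
On $K=L^2(P^-)\otimes L^2(P^+)$, define
\[
S^-(\gamma)=\gamma(P^-\otimes1)\vee((P^-)'\otimes1),\qquad S^+(\gamma)=\gamma(1\otimes P^+)\vee(1\otimes(P^+)').
\]
These algebras commute and generate all bounded operators on $K$.
Composing $\gamma$ with $\Ad u$ conjugates them by $u$, and for a product automorphism they are type I factors.
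The hypothesis therefore makes $S^-(\gamma)\otimes S^-(\wt\gamma)=S^-(\gamma\otimes\wt\gamma)$ a type I factor.
So $S^-(\gamma)$ is a type I factor, and $K=K^-\otimes K^+$ with $S^\pm(\gamma)$ acting on $K^\pm$.

The commutant of $(P^\pm)'$ on $K^\pm$ contains $\gamma(P^\pm)$.
It equals $\gamma(P^\pm)$, because the tensor product of the two commutants is $P^-\otimes P^+$.
As it is infinite, there is a unitary $v^\pm\colon L^2(P^\pm)\to K^\pm$ intertwining the actions of $(P^\pm)'$.
Then $u=v^-\otimes v^+$ lies in $P^-\otimes P^+$ and $uP^\pm u^*=\gamma(P^\pm)$.
So $\Ad u^*\circ\gamma$ is a product automorphism.
\end{proof}

\begin{proposition}
\label{prop:boost}
The pair of ends in Lemma \ref{lem:ends} has a boost pair.
Its rate $\kappa(M,I)$ satisfies $\kappa(M,I)+\kappa(\wt M,\wt I)=0$.
\end{proposition}
\begin{proof}
Let $\varphi$ be the tensor product of the trace on $F$ and a weight on $F'\cap M$.
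Then $\sigma^\varphi$ fixes $I$ pointwise and preserves $P$.
Choose $\wt\varphi$ on $\wt M$ in the same way, and weights $\chi^\pm$ on $N^\pm$ using $F^\pm$.
The flows $\sigma^\varphi\otimes\sigma^{\wt\varphi}$ and $\sigma^{\chi^-}\otimes\sigma^{\chi^+}$ both fix $I\otimes\wt I$, so the Connes cocycle between them lies in $Q^-\otimes Q^+$.

Fix $t$.
By Lemma \ref{lem:descent}, we can write $\sigma^\varphi_t|_P=\Ad u\circ(\alpha\otimes\beta)$ and $\sigma^{\wt\varphi}_t|_{\wt P}=\Ad\wt u\circ(\wt\alpha\otimes\wt\beta)$.
By Fact \ref{f:tensor}, there is a unitary $w\in Q^-$ with $\alpha\otimes\wt\alpha=\Ad w\circ\sigma^{\chi^-}_t$ on $Q^-$.
The automorphism $(\Ad w\circ\sigma^{\chi^-}_t)\otimes\id$ of $N^-\otimes N^+$ fixes $I$ and $P^+$ and acts by $\alpha$ on $P^-$.
It therefore preserves $M$, and extends $\alpha$ to an element of $G^-$.
Likewise $\beta$ extends to an element of $G^+$, and $\sigma^\varphi_t=\Ad u\circ\alpha\beta$ on $M$.

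The quadruples $(t,u,\alpha,\beta)$ satisfying this equation form a closed subgroup of the Polish group $\R\times(U(P)\rtimes(G^-\times G^+))$.
We have shown that this subgroup maps onto $\R$, so there is a Borel section $t\mapsto(u_t,\alpha_t,\beta_t)$ \cite[Theorem 12.17]{kechris}.
By Fact \ref{f:tensor}, the map $t\mapsto\alpha_t|_{P^-}$ induces a homomorphism $\R\to\Out P^-$.
Fact \ref{f:lift} lets us change each $\alpha_t$ by a unitary of $P^-$ to obtain a flow on $P^-$.
The restriction $G^-\to\Aut P^-$ is a continuous injection of Polish groups, so $t\mapsto\alpha_t\in G^-$ is now a Borel homomorphism, hence a flow on $M$.
We treat $\beta$ in the same way.
The flow $\alpha\beta$ agrees with $\sigma^\varphi$ in $\Out M$, so it is a modular flow by Facts \ref{f:lift} and \ref{f:cocycle}.

Finally, $Q^-,I\otimes\wt I,Q^+$ give a pair of ends of $M\otimes\wt M$.
One boost pair for it is the tensor product of boost pairs for $M$ and $\wt M$.
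Another is $(\sigma^{\chi^-}\otimes\id,\id\otimes\sigma^{\chi^+})$.
The last claim follows from Lemma \ref{lem:unique} and Example \ref{ex:product}.
\end{proof}

\subsection{The central charge}

\begin{proposition}
\label{prop:c}
The number
\[
c(B):=\frac{12}{\pi}\,\kappa(M,I)
\]
depends only on $B$.
It is additive under stacking, vanishes on trivial chains, satisfies $c(\wt B)=-c(B)$ and is invariant under equivalence.
\end{proposition}
\begin{proof}
Let $I\subseteq I_1$ be two interiors of $M$, and take $\wt M=\wt B[a,b]$.
With the subscript $1$ marking the objects built from $I_1$, we have $P^\pm\otimes1\subseteq N^\pm=J_1^\pm\vee Q_1^\pm$.
Hence $P^\pm\subseteq I_1\vee P_1^\pm$, and a boost pair for $I_1$ is also one for $I$.
So we may assume $I=B[m-5r,m+5r]$.

We can then take $\wt M=\wt B[m-10r,m+10r]$ in Proposition \ref{prop:boost}, which shows that $\kappa$ depends on $M$ only through $m$.
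The segment $B[m-10r,m+10r+1]$ with interior $B[m-5r,m+5r+1]$ is centred at both $m$ and $m+1$, with the same $P^\pm$ by Lemma \ref{lem:ends}.
So $\kappa$ does not depend on $m$.
It does not depend on $\wt B$ or $r$ either, because the ends of a long interval with a long interior are defined without them.

Boost pairs can be tensored, which gives additivity.
For a trivial chain we can use the trace and trivial flows.
Proposition \ref{prop:boost} gives $c(\wt B)=-c(B)$.
Two close chains on $\Z$ have a common inverse, so they have the same $c$.
\end{proof}

\section{The types of segments}
\label{sec:types}

\subsection{The quantization condition}

\begin{proposition}
\label{prop:quant}
Let $M$ be a factor with a pair of ends and a boost pair with $\kappa\neq0$.
Then $M$ has type $\III_1$, or it has type $\III_\lambda$ with $0<\lambda<1$ and $\kappa\tau^2\in2\pi\Z$, where $\tau=2\pi/|\log\lambda|$.
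\end{proposition}
\begin{proof}
Let $\ell_s$ be the canonical unitaries of $P^-\rtimes_\alpha\R$, and let $\theta$ be the dual action, with $\theta_p(\ell_s)=e^{ips}\ell_s$.
The algebra
\[
Z^-=(P^-)'\cap(P^-\rtimes_\alpha\R)
\]
carries the commuting flows $\theta$ and $\rho_s=\Ad\ell_s$.
The flow $\theta$ is ergodic on $Z^-$, because $P^-$ is a factor.
The joint spectrum $\Sigma\subseteq\R^2$ of $(\theta,\rho)$ on $Z^-$ is thus a closed subgroup (Fact \ref{f:spectrum}).

\emph{Step 1: every $(t,\mu)\in\Sigma$ satisfies $t\mu\in2\pi\Z$.}
Let $\mathsf q$ be the position operator on $L^2(\R)$, and define $\mathsf p$ by $(e^{it\mathsf p}\xi)(s)=\xi(s-t)$.
For $x\in P^-\rtimes\R$ and $y\in Z^-$, consider the decomposable operators
\[
\hat x=\int\theta_p(x)\otimes dE_{\mathsf p}(p),\qquad\check y=\int\rho_s(y)\otimes dE_{\mathsf q}(s).
\]
The normal homomorphism $x\mapsto\hat x$ sends $x\in P^-$ to $x\otimes1$ and $\ell_t$ to $\ell_t\otimes e^{it\mathsf p}$.
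All of these commute with $\check y$. Hence $\hat x\check y=\check y\hat x$ for all $x$ and $y$.

Choose $x_n\in Z^-$ of norm one such that $\|\theta_p(x_n)-e^{ipt}x_n\|$ and $\|\rho_s(x_n)-e^{is\mu}x_n\|$ tend to zero uniformly on compact sets.
Apply the commutation relation with $x=x_n$ and $y=x_n^*$ to $\eta\otimes\xi$, for a fixed unit vector $\xi\in L^2(\R)$.
Uniformly over unit vectors $\eta$, we find
\[
x_nx_n^*\eta\otimes e^{it\mathsf p}e^{-i\mu\mathsf q}\xi-x_n^*x_n\eta\otimes e^{-i\mu\mathsf q}e^{it\mathsf p}\xi\longrightarrow0.
\]
By the Weyl relation, $\|e^{it\mu}x_nx_n^*-x_n^*x_n\|\to0$.
Evaluate this in a state taking the value $1$ on $x_nx_n^*$.
We see that $e^{it\mu}$ is a limit of non-negative numbers, so it equals $1$.

\emph{Step 2: $\Sigma$ is discrete.}
Otherwise $\Sigma$ contains a line through the origin.
By Step 1 this line is a coordinate axis.
Applying Step 1 to its cosets shows that it is all of $\Sigma$.
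So $Z^-\neq\C$, and one of $\theta$ and $\rho$ is trivial on $Z^-$.
It cannot be $\theta$, which is ergodic.

Suppose that $\rho$ is trivial on $Z^-$.
Since $Z^-$ also commutes with $P^-$, $I$ and $P^+$, it is central in $M\rtimes_\alpha\R$.
It is therefore fixed by the modular flow of the dual weight of $\psi$.
By \eqref{eq:kappa} and Fact \ref{f:crossed}, that flow acts on $P^-\rtimes\R$ as $\theta_{\kappa t}\rho_t$.
As $\kappa\neq0$, the flow $\theta$ is again trivial on $Z^-$, which is a contradiction.

\emph{Step 3: $\Sigma=\Z\,(t_0,-\kappa t_0)$ for some $t_0$ with $\kappa t_0^2\in2\pi\Z$.}
Since $\Sigma$ is discrete, each $(t,\mu)\in\Sigma$ has an eigenoperator, which we can take to be unitary by ergodicity.
It has the form $v^*\ell_t$ with $v\in P^-$, and $\alpha_t=\Ad v$ on $M$.
Then \eqref{eq:kappa} and Fact \ref{f:cocycle} give
\[
v^*\alpha_s(v)=v^*\sigma^\psi_s(v)=(D(\psi\circ\alpha_t):D\psi)_s=e^{i\kappa ts}.
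\]
So $\mu=-\kappa t$, and the claim follows from Steps 1 and 2.

\emph{Step 4: the flow of weights.}
View the core $M\rtimes_{\sigma^\psi}\R$ inside $M\rtimes_{(\alpha,\beta)}\R^2$ using the diagonal subgroup.
Its dual action is the restriction of the dual action of the first copy of $\R$.
Because $I$ is fixed pointwise, the fixed point description in Fact \ref{f:crossed} gives
\[
I'\cap(M\rtimes\R^2)=(P^-\rtimes_\alpha\R)\otimes(P^+\rtimes_\beta\R).
\]
The centre of the core commutes with $I$ and $P^-$, so it lies in $Z^-\otimes(P^+\rtimes_\beta\R)$.
The flow of weights is the restriction of $\theta\otimes\id$, so its spectrum is contained in $t_0\Z$.
It is therefore trivial, or it has least period $2\pi/\tau$ for some positive $\tau\in t_0\Z$.
Now apply Fact \ref{f:types}.
\end{proof}

\subsection{Realizing the allowed types}

Crossing a factor by its modular flow makes it semifinite~\cite{takesaki}, a step that can be read physically as adding a clock~\cite{witten}.
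A single clock would couple the two ends of a segment, so we add one at each end.

\begin{proposition}
\label{prop:realize}
Let $B$ be an invertible chain on $\Z$ and let $\kappa=\pi c(B)/12$.
Let $\Lambda\subseteq\R$ be a closed subgroup with $\kappa st\in2\pi\Z$ for all $s,t\in\Lambda$.
Then there is a factor $N$ with a modular flow whose restriction to $\Lambda$ is inner, such that for every factor $E$, the algebra $N\otimes E$ is isomorphic to a segment of $B$ stacked with a trivial chain.
\end{proposition}
\begin{proof}
Take $M=B[-12r,12r]$ and $I=B[-10r,10r]$, with a boost pair $(\alpha,\beta)$ and weight $\psi$.
Let $C$ be a factor of type $\III_1$ with a weight $\chi$.
We let $(g,h)\in\Lambda^2$ act on $M_1=C\otimes M\otimes C$ by $\sigma^\chi_g\otimes\alpha_g\beta_h\otimes\sigma^\chi_h$, and put $M_2=M_1\rtimes\Lambda^2$.

Consider the dual weight of $\chi\otimes\psi\otimes\chi$.
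Its modular flow acts on $M_1$ by $\sigma^\chi_t\otimes\alpha_t\beta_t\otimes\sigma^\chi_t$ and multiplies $\ell_{(g,h)}$ by $e^{i\kappa(g-h)t}$.
For $t\in\Lambda$ this phase is $1$, so the modular automorphism is $\Ad\ell_{(t,t)}$.

To see that $M_2$ is a factor, embed it by $\ell_{(g,h)}\mapsto\ell_g\otimes\ell_{(g,h)}\otimes\ell_h$ in
\[
(C\rtimes\Lambda)\otimes(M\rtimes\Lambda^2)\otimes(C\rtimes\Lambda).
\]
We have $C'\cap(C\rtimes\Lambda)=\C$ by Fact \ref{f:types}, so a central element of $M_2$ lies in the middle tensor factor.
It is then fixed by the dual actions on the two outer factors, which restrict to the dual action on $M_2$.
So it lies in the factor $M_1$ and is a scalar.

In the regular representation, $M_2$ is generated by $I$ and the two algebras
\[
(C\otimes P^-)\rtimes\Lambda,\qquad(P^+\otimes C)\rtimes\Lambda,
\]
each of which acts on its own copy of $L^2(\Lambda)$.
Choose a trivial chain $A'$ whose site $-12r$ carries the first copy of $C$, the first copy of $L^2(\Lambda)$ and $E$, and whose site $12r$ carries the second copies.
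Then $M_2\otimes A'[-10r,10r]\otimes E$ is a segment of $B\otimes A'$ centred at $0$.
We take $N=M_2\otimes A'[-10r,10r]$.
\end{proof}

\begin{theorem}
\label{th:main}
Let $B$ be an invertible chain on $\Z$ and let $c=c(B)$.
If $c\neq0$, the types of the segments of chains equivalent to $B$ are exactly $\III_1$ and $\III_{\lambda_n}$ with $\lambda_n=\exp(-\pi\sqrt{|c|/(6n)})$, $n\ge1$.
If $c=0$, they include $\II_\infty$ and all $\III_\lambda$ with $0\le\lambda\le1$.
\end{theorem}
\begin{proof}
With $\kappa=\pi c/12$ and $\tau=2\pi/|\log\lambda|$, the equation $|\kappa|\tau^2=2\pi n$ says that $\lambda=\lambda_n$.
For $c\neq0$, Propositions \ref{prop:c} and \ref{prop:quant} therefore exclude all other types.

For existence we use Proposition \ref{prop:realize} and Fact \ref{f:types}.
Type $\III_1$ is obtained from $\Lambda=0$ and $E$ of type $\III_1$.
Type $\III_{\lambda_n}$ is obtained from $\Lambda=\tau\Z$ and the Powers factor $E=R_{\lambda_n}$.
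If $c=0$ we can take $\Lambda=\R$, which makes $N$ an infinite semifinite factor.
We then choose $E$ of type $\II_1$ or $\III_\lambda$.
\end{proof}

\section{A comparison with conformal nets}
\label{sec:cft}

Let $\mathcal A$ be a holomorphic conformal net, by which we mean a diffeomorphism covariant, completely rational net with only the vacuum sector.
Restrict it to the real line and put $B_x=\mathcal A((x,x+1))$.
By strong additivity, $B[p,q]=\mathcal A((p,q+1))$.
According to \cite[Theorem E]{jst}, the discretization of $\mathcal A\otimes\mathcal A^{\mathrm{op}}$ is isomorphic with bounded spread to a tensor product of type I factors.
So $B$ is an invertible chain.

\begin{proposition}
\label{prop:cft}
If $\mathcal A$ has central charge $c_{\mathcal A}$, then $c(B)=\pm c_{\mathcal A}$, with the same sign for all $\mathcal A$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the vacuum vector and $\omega$ the vacuum state.
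Let $T(f)$ be the stress tensor smeared with a smooth vector field $f$, normalized so that $e^{itT(f)}$ implements the flow of $f$.
These groups act smoothly on the smooth vectors, which include $\Omega$~\cite{gw}.
In a Möbius coordinate $x$ on the line we have, with a universal sign~\cite{fh},
\begin{equation}
\label{eq:vir}
i\langle\Omega,[T(f),T(h)]\Omega\rangle=\pm\frac{c_{\mathcal A}}{24\pi}\int f'''h\,dx.
\end{equation}

Let $M=\mathcal A(J)$ for a long interval $J$ with integer endpoints.
By the Bisognano--Wichmann property~\cite{bgl}, we have $\sigma^\omega_t=\Ad e^{itT(d)}$, where $d=\pm2\pi x\,\partial_x$ in a coordinate with $J=(0,\infty)$.
Let $f$ and $f_+$ be vector fields supported close to the left and right endpoint of $J$, and equal to $d$ near that endpoint.
Let $h$ equal $d-f-f_+$ on $J$ and vanish outside $J$.
Put $V_s=e^{isT(f)}$, and let $\alpha_s=\Ad V_s$ and $\beta_s=\Ad e^{isT(f_+)}$ on $M$.

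The unitary $w_t=e^{itT(d-h)}e^{-itT(d)}$ commutes with the algebra of the complementary interval, so it lies in $M$ by Haag duality.
It is a cocycle for $\sigma^\omega$, and $\Ad w_t\circ\sigma^\omega_t=\alpha_t\beta_t$.
Hence $(\alpha,\beta)$ is a boost pair, with weight $\psi$ given by $(D\psi:D\omega)_t=w_t$.
The chain rule for Connes cocycles and \eqref{eq:kappa} give
\[
g_s(t):=\omega\big((D(\omega\circ\alpha_s):D\omega)_t\big)=e^{i\kappa st}\,\omega\big(\alpha_{-s}(w_t^*)\,w_t\big).
\]

The function $g_s$ is the Fourier transform of the spectral measure $\nu_s$ of the logarithm of the relative modular operator in the vector $\Omega$.
This is a probability measure with $\int e^y\,d\nu_s(y)=\omega(\alpha_s(1))=1$.
Since $g_s$ is smooth, $\nu_s$ has mean $-ig_s'(0)$, which is at most zero by Jensen's inequality.
On smooth vectors, the derivative of $w_t$ at $t=0$ is $-iT(h)$. So
\[
\kappa s+\langle V_s\Omega,T(h)V_s\Omega\rangle-\langle\Omega,T(h)\Omega\rangle\le0
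\]
for all $s$, with equality at $s=0$.
The derivative at $s=0$ must vanish, which gives $\kappa=i\langle\Omega,[T(f),T(h)]\Omega\rangle$.
Finally $h=d-f$ on the part of the support of $f$ inside $J$, and integration by parts yields
\[
\int_0^\infty f'''(d-f)\,dx=(2\pi)^2-\tfrac12(2\pi)^2=2\pi^2.
\]
By \eqref{eq:vir} we get $\kappa=\pm\pi c_{\mathcal A}/12$.
\end{proof}

\begin{conclusion}
In the equivalence class of the $E_8$ net at level one, the types of segments are exactly $\III_1$ and $\III_\lambda$ with $\lambda=e^{-2\pi/\sqrt{3n}}$, $n\ge1$.
The smallest value is $\lambda\approx0.0266$.
\end{conclusion}

\section{Invertible states in the plane}
\label{sec:plane}

Let $\omega$ be a pure state of a lattice system in the plane, normal on finite sets of sites.
For a region $R$, let $M_R$ be the von Neumann algebra generated by the observables in $R$ in the GNS representation.
It is a factor because $\omega$ is pure.
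Cones have opening angle strictly between $0$ and $2\pi$.

We call $\omega$ \emph{invertible} if there is a state $\wt\omega$ for which one of the following holds, possibly after stacking with pure product states.
\begin{enumerate}
\item The sites are finite-dimensional. For every good conical cover in the sense of~\cite{sopenko2}, the state $\omega\otimes\wt\omega$ is obtained from a pure product state by an inner automorphism and two layers of automorphisms supported on disjoint cones of the cover.
\item The lattice is $\Z^2$ and the sites may be infinite-dimensional. The state $\omega\otimes\wt\omega$ is obtained from a pure product state by a finite-depth circuit~\cite{jst}.
\end{enumerate}
Phases are defined by the same operations.
The first case covers states that are invertible by a sufficiently local Hamiltonian evolution~\cite{no,sopenko2}.

\begin{theorem}
\label{th:cones}
An invertible state $\omega$ determines a real number $c(\omega)$, which is additive under stacking and constant on phases.
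If $c(\omega)\neq0$, then for every cone $R$ the factor $M_R$ has type $\III_1$ or $\III_{\lambda_n}$, where $\lambda_n=\exp(-\pi\sqrt{|c(\omega)|/(6n)})$ for some $n\ge1$.
\end{theorem}
\begin{proof}
We stack $\omega$ and $\wt\omega$ with product states that have infinitely many non-trivial sites in every cone.
This only tensors the cone algebras with type I factors.
Partition the plane into cones $R_1,\dots,R_k$ with apex at the origin, numbered clockwise, with $k\ge100$.
Put $B_x=M_{R_x}$, and define $\wt B$ from $\wt\omega$ in the same way.

Choose a sufficiently fine cover in the first case, and delete finitely many gates near the origin in the second.
Inner automorphisms do not change the class of a representation.
So the GNS representation of $\omega\otimes\wt\omega$ is equivalent to $\pi_0\circ\gamma$, where $\pi_0$ belongs to a pure product state and $\gamma^{\pm1}$ spreads each $R_x$ only into its neighbours.
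Any further product states needed here are included in $\wt\omega$.
The cone algebras of $\pi_0$ have type I, so $B$ is an invertible chain of spread $1$ on $\{1,\dots,k\}$.
We set $c(\omega)=c(B)$.

An interval of cones with a given interior has the same ends in any finer partition.
By Proposition \ref{prop:c}, the number $c(\omega)$ therefore does not depend on the partition, nor on the cone at which the numbering starts.
It is additive.
Two states in the same phase have a common inverse $\wt\omega$, and both have central charge $-c(\wt\omega)$.

Now let $R$ be any cone.
Choose cones $R^-\subseteq R^+$ with apex at the origin, whose intervals of directions are slightly smaller and slightly larger than that of $R$.
The region $(R\cap R^+)\cup R^-$ differs from $R$ in finitely many sites, so the two algebras agree up to type I tensor factors.
For a fine enough partition, its algebra is a segment of $B$.
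Proposition \ref{prop:quant} now gives the type.
\end{proof}

\begin{example}[coupled wires]
\label{ex:wires}
Let $B$ be an invertible chain on $\Z$.
Following~\cite{jst}, put a copy of the trivial chain $A$, and hence of $B\otimes\wt B$, on each row of $\Z^2$.
Let $\gamma$ move every copy of $\wt B$ up by one row, and let $\omega$ be a pure product state composed with $\gamma$.
This state is invertible in the second sense, because $\gamma\otimes\gamma^{-1}$ is a finite-depth circuit.

To compute $c(\omega)$, insert many adjacent wide vertical half-strips in $\{y\ge0\}$ between two cones of the partition.
The proof of Theorem \ref{th:cones} again gives an invertible chain.
Along the cones, its central charge is $c(\omega)$.
Along the half-strips, it is close to a regrouping of $B$ stacked with a trivial chain, because $\gamma$ maps the upper half-plane onto one copy of $B$ and the rows $y\ge1$.
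So $c(\omega)=c(B)$.
In particular, every multiple of $8$ occurs.
\end{example}

\begin{remark}
For a factor of type $\III_\lambda$, the largest embezzlement error of a normal state is $2(1-\sqrt\lambda)/(1+\sqrt\lambda)$~\cite{lsww}.
For the cone algebras in a phase with $c\neq0$, this error is thus at most $2\tanh\big(\frac\pi4\sqrt{|c|/6}\big)$.
The bound is uniform over the phase, and is smaller than the value $2$ of a semifinite factor.
\end{remark}

\section{Relation to the classification of phases}
\label{sec:outlook}

Jones, Sopenko and Thorngren conjecture that two-dimensional bosonic invertible phases form a copy of $\Z$ generated by the $E_8$ phase~\cite{jst}.
This would imply that a chain with $c=0$ is equivalent to a trivial one, so that type I occurs as well.
Theorem \ref{th:main} only reaches type II, and we do not know how to take the last step.

Theorem \ref{th:main} also shows that the equivalence class of the boundary chain never forces type $\III_1$.
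If an invertible phase satisfies the conjecture of~\cite{lsw}, the reason must involve locality along the edges of the cone.
The construction in Proposition \ref{prop:realize} does not control this locality, so we leave open whether the types $\III_{\lambda_n}$ occur for cones.

We have not computed $c(\omega)$ for a chiral model with finite-dimensional sites, and we have not treated fermions.
We expect a graded version of our argument to apply to Chern insulators and to the $p+ip$ superconductor.

\appendix

\section{Von Neumann algebras}

Unless another source is given, the following results can be found in~\cite{takesaki}.

\begin{fact}[tensor products]
\label{f:tensor}
We have $(M_1\otimes M_2)'=M_1'\otimes M_2'$.
An operator lies in $M_1\otimes M_2$ exactly when its left slices lie in $M_1$ and its right slices lie in $M_2$.
If $F\subseteq M$ is a type I factor with the same unit, then $M=F\otimes(F'\cap M)$.
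If a product automorphism of a tensor product of two factors is inner, so are both of its components.
Two normal representations of a factor with infinite commutants are unitarily equivalent.
\end{fact}

\begin{fact}[cocycles, \cite{connes}]
\label{f:cocycle}
Two modular flows are related by $\sigma^\psi_t=\Ad(D\psi:D\varphi)_t\circ\sigma^\varphi_t$.
Every continuous unitary cocycle for $\sigma^\varphi$ has the form $(D\psi:D\varphi)$.
Two weights on a factor with the same modular flow are proportional.
For a unitary $v$, we have $(D(\psi\circ\Ad v):D\psi)_t=v^*\sigma^\psi_t(v)$.
\end{fact}

\begin{fact}[lifting]
\label{f:lift}
The Borel cohomology groups $H^2(\R,U(1))$ and $H^3(\R,U(1))$ vanish~\cite{wigner}.
By the first, two flows on a factor $M$ that agree in $\Out M$ differ by a continuous unitary cocycle.
By the second and Sutherland's theorem~\cite{sutherland}, if $M$ is an infinite factor and a Borel map $\R\to\Aut M$ induces a homomorphism to $\Out M$, then some flow induces the same homomorphism.
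\end{fact}

\begin{fact}[crossed products]
\label{f:crossed}
Let $\gamma$ be an action of a second countable locally compact abelian group $G$ on $M$.
Then $M\rtimes G$ is the fixed point algebra of the diagonal action on $M\otimes B(L^2(G))$.
The fixed point algebra of the dual action is $M$.
For a closed subgroup $H$, the algebra generated by $M$ and the $\ell_h$ with $h\in H$ is $M\rtimes H$.
The modular flow of the dual weight of $\psi$ restricts to $\sigma^\psi$ on $M$ and sends $\ell_g$ to $\ell_g\,(D(\psi\circ\gamma_g):D\psi)_t$.
\end{fact}

\begin{fact}[types, \cite{connes,ct}]
\label{f:types}
The centre of the core $M\rtimes_{\sigma^\psi}\R$ of a factor $M$ is the relative commutant of $M$ in the core.
The dual action on this centre is the flow of weights.
It is trivial exactly for type $\III_1$, and has least period $|\log\lambda|$ exactly for type $\III_\lambda$ with $0<\lambda<1$.
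A factor with an inner modular flow is semifinite.
If $N$ is a factor, then $N\otimes E$ has the same type $\III_\lambda$ as $E$ in each of these cases:
\begin{enumerate}
\item $E$ has type $\III_1$;
\item $N$ is semifinite;
\item $E$ is the Powers factor $R_\lambda$, and a modular flow of $N$ is inner at time $2\pi/|\log\lambda|$.
\end{enumerate}
\end{fact}

\begin{fact}[spectra]
\label{f:spectrum}
Let $\gamma$ be an action of $\R^k$ on a von Neumann algebra.
A character $\chi$ lies in its Arveson spectrum exactly when there are elements $x_n$ of norm one with $\|\gamma_g(x_n)-\chi(g)x_n\|\to0$ uniformly on compact sets.
An isolated point of the spectrum is an eigenvalue.
An element $g$ acts trivially exactly when $\chi(g)=1$ for all $\chi$ in the spectrum.
If $\gamma$ is ergodic, its spectrum equals its Connes spectrum and is a closed subgroup.
\end{fact}

\end{document}
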